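\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\e}{\varepsilon}

\theoremstyle{plain}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{mainthm}[defn]{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[defn]{Remark}

\begin{document}

\title[Generic hyperbolicity of minimal geodesics]{Generic hyperbolicity of the set of all \\ minimal geodesics on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A geodesic on a closed surface is minimal if its lifts to the universal cover minimize length between any two of their points. We prove that on every closed, orientable surface of positive genus, the Finsler metrics whose minimal geodesics form a uniformly hyperbolic set are open and dense in the $C^2$ topology. The same holds among reversible Finsler metrics. For these metrics all shortest closed geodesics and the Aubry sets of all non-zero cohomology classes are hyperbolic with common constants. Moreover, either the geodesic flow is Anosov or the minimal directions form a set of Hausdorff dimension less than three.
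\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout, $M$ is a closed, orientable surface of genus $\geq 1$, with universal cover $X$ and deck group $\Gamma$. We fix a metric $g$ on $M$ of constant curvature $0$ or $-1$ and compactify $X$ by the circle at infinity $S^1$ of $g$. Let $SM=(TM-0)/\R_{>0}$ be the bundle of oriented directions. We identify it with the unit tangent bundle of any Finsler metric $F$, so that all geodesic flows $\phi_F^t$ act on $SM$. Finsler metrics are $C^\infty$ off the zero section and strongly convex, but need not be reversible. The $C^k$ topology on them is that of the functions $F/|.|_g$ on $SM$.

A geodesic $c:\R\to X$ is \emph{minimal}, and a geodesic $c:[0,\infty)\to X$ is a \emph{ray}, if each of its segments is a shortest connection of its endpoints. The subject of this paper is the compact, $\phi_F^t$-invariant set
\[ \M(F):=\{v\in SM : \text{the $F$-geodesic $c_v$ lifts to a minimal geodesic}\}. \]
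Its study goes back to H. M. Morse and G. A. Hedlund. The Finsler case of their theory is due to E. M. Zaustinsky \cite{zaustinsky}.

\begin{thm}[Morse \cite{morse}, Hedlund \cite{hedlund}]\label{morse}
Minimal segments in $(X,F)$ stay within a uniformly bounded distance of the $g$-geodesic segments with the same endpoints. Every ray $c$ has an endpoint $c(\infty)\in S^1$, which depends continuously on $\dot c(0)$. Every point of $X$ is joined to every point of $S^1$ by a ray.
\end{thm}

On the torus, the way in which minimal geodesics are ordered is described by Aubry--Mather theory, cf.\ V. Bangert \cite{bangert}. For higher genus the corresponding description was given by J. P. Schr\"oder. We shall use the following part of it, which also rests on \cite{generic}.

\begin{thm}[Schr\"oder {\cite[Corollaries 1.5 and 1.13]{part2}}]\label{schroeder}
Let $M$ have genus $>1$ and let $F$ be a Finsler metric. For a $C^\infty$-residual set of functions $\omega:M\to(0,\infty)$, the metric $\omega F$ has the following property. If $c,c'$ are rays with $c(\infty)=c'(\infty)$ and $c'(0)=c(a)$ for some $a>0$, then $c'(t)=c(t+a)$ for all $t\geq0$.
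\end{thm}

These results are topological. They leave open how stable the minimal geodesics of a typical metric are. The strongest possible answer is that $\M(F)$ is \emph{hyperbolic}. This means that over $\M(F)$ the flow direction is complemented by invariant line bundles $E^s,E^u$ with
\[ \|d\phi_F^t|_{E^s}\|,\ \|d\phi_F^{-t}|_{E^u}\|\leq Ce^{-\lambda t}\qquad\forall t\geq 0, \]
for some constants $C,\lambda>0$.

Let us recall what is known in this direction. D. Goroff \cite{goroff} showed that the minimizing orbits of the standard map are uniformly hyperbolic when the parameter is large. For generic twist maps, P. Le Calvez \cite{lecalvez} obtained hyperbolic Aubry--Mather sets for an open and dense set of rotation numbers. D. Massart \cite{massart} proved an analogous statement for Tonelli Lagrangians on surfaces and an open and dense set of cohomology classes. Closest to our work is the theorem of G. Contreras, A. Figalli and L. Rifford \cite{CFR}: on a surface, the Aubry set of a given Tonelli Hamiltonian becomes hyperbolic after adding a potential from a $C^2$-open and dense set. Contreras \cite{contreras} deduced from it the $C^2$ version of Ma\~n\'e's conjecture on surfaces.

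None of these genericity theorems covers all cohomology classes at once. In higher genus, moreover, the Aubry sets are only a small part of $\M(F)$. Their geodesics do not cross themselves, whereas $\M(F)$ contains a closed geodesic in every non-trivial free homotopy class and has positive topological entropy. We prove that the whole set is generically hyperbolic.

\begin{mainthm}\label{main}
Let $M$ be a closed, orientable surface of genus $\geq1$. The Finsler metrics $F$ for which $\M(F)$ is hyperbolic are $C^2$-open and $C^2$-dense in the space of all Finsler metrics on $M$. The same is true in the space of reversible Finsler metrics.
\end{mainthm}

In the following corollaries, $F$ is any metric in this open and dense set.

\begin{cor}\label{cor aubry}
The shortest closed geodesics in all non-trivial free homotopy classes are hyperbolic. So are the Mather, Aubry and Ma\~n\'e sets of $\frac12F^2$ for all non-zero cohomology classes, rescaled to unit speed. The constants $C,\lambda$ do not depend on the class.
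\end{cor}

Along a minimal geodesic the second variation of length is non-negative. Generically it has a uniform spectral gap.

\begin{cor}\label{cor gap}
Let $K$ be the flag curvature of $F$. There is $\mu>0$ such that for every unit speed minimal geodesic $c$ and every $w\in C_c^\infty(\R)$
\[ \int_\R \big(w'^2-K(\dot c)\,w^2\big)\,dt\geq\mu\int_\R w^2\,dt. \]
\end{cor}

\begin{cor}\label{cor dimension}
Either $\M(F)=SM$ and $\phi^t_F$ is an Anosov flow, or $\M(F)$ has Hausdorff dimension less than $3$, and hence Liouville measure zero.
\end{cor}

The proof of density has a global and a local part, which are linked by the following notion.

\begin{defn}
The metric $F$ has \emph{sparse minimal directions} if for every $x\in M$ the set $\M(F)\cap S_xM$ is nowhere dense in the circle $S_xM$.
\end{defn}

The global part uses only conformal, $C^\infty$-small perturbations.

\begin{thm}\label{thm sparse}
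Let $F$ be a Finsler metric on $M$. For a $C^\infty$-residual set of functions $\omega:M\to(0,\infty)$, either $\omega F$ has sparse minimal directions, or $M$ has genus $>1$ and $\M(\omega F)=SM$.
\end{thm}

\begin{thm}\label{thm perturb}
A Finsler metric with sparse minimal directions is a $C^2$ limit of Finsler metrics $\tilde F$ with $\M(\tilde F)$ hyperbolic. If it is reversible, the metrics $\tilde F$ can be chosen reversible.
\end{thm}

Here is the idea behind Theorem \ref{thm perturb}. We charge the geodesics which cross a transversal an extra length, depending on the point of crossing. This function has a fine pattern: it is slightly convex, except on narrow, concave ridges. A nearly degenerate geodesic through a ridge can be shortened by sliding it off the ridge. The new minimal geodesics therefore see only the convex part, and this makes them non-degenerate.

The profile is a smoothed version of S. Aubry's piecewise parabolic model \cite{aubry}, and concavity as an obstruction to minimality is familiar from the work of J. N. Mather \cite{mather}. The difficulty is that a ridge can make a geodesic degenerate if its stability just balances the concavity. We therefore confine the ridges to nearly degenerate directions, and we let them end only in directions which are not minimal. Theorem \ref{thm sparse} provides such directions wherever they are needed.

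\begin{remark}
On the torus, Main Theorem \ref{main} is false in the $C^k$ topology for large $k$. Indeed, by KAM theory every metric $C^k$-close to a flat one has invariant tori of minimal geodesics carrying a linear flow. For genus $>1$ we do not know whether density holds in $C^k$ for some $k>2$.

Our perturbation depends on the direction, whereas those in \cite{CFR,contreras} are potentials. In particular, it does not preserve the class of Riemannian metrics, and we do not prove Main Theorem \ref{main} within that class.
\end{remark}

{\bf Structure of this paper.}
Section \ref{sec basics} collects facts on minimal geodesics and their second variation, including the openness part of Main Theorem \ref{main}. In Section \ref{sec main} we prove Theorems \ref{thm sparse} and \ref{thm perturb} and deduce density. The corollaries are proved in Subsection \ref{sec cor}.

\section{Basics on minimal geodesics and their second variation}\label{sec basics}

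\subsection{Asymptotic directions}

We write $c(\pm\infty)\in S^1$ for the two endpoints of a minimal geodesic. Two distinct minimal geodesics cannot pass through the same two points in the same order, since a curve with a corner can be shortened. By Theorem \ref{morse}, a limit of minimal segments from $o$ to points $x_n\to\xi\in S^1$ is a ray with endpoint $\xi$.

On the torus $\R^2/\Z^2$ we call $c(\infty)=-c(-\infty)$ the \emph{direction} of $c$. We need the following classical facts.

\begin{thm}[\cite{hedlund,bangert}; for Finsler metrics \cite{zaustinsky,torus}]\label{torus}
Let $M=\R^2/\Z^2$. At most two minimal geodesics of a given direction pass through a given point.

Let $q\in\Z^2$ be primitive. The shortest closed curves in the class $q$ are simple. Their lifts are precisely the periodic minimal geodesics of direction $q/|q|$, and no minimal geodesic of this direction crosses them. Every other minimal geodesic of this direction is heteroclinic between two neighboring periodic ones. Any two neighbors are connected by minimal heteroclinics in both senses.
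\end{thm}

\subsection{The index form}

Fix $F$. Let $c$ be an $F$-geodesic of unit speed and $\nu$ its $g$-unit normal field. The map $(t,y)\mapsto\exp^g_{c(t)}(y\nu(t))$ is an immersion near $\{y=0\}$. We call $(t,y)$ \emph{graph coordinates along $c$}, and we describe a direction $\partial_t+\theta\partial_y$ by $(t,y,\theta)$.

On a compact interval, a curve $C^1$-close to $c$ is a graph $y=u(t)$. Its length is
\[ \int L(t,u,u')\,dt,\qquad L(t,y,\theta):=F(\partial_t+\theta\partial_y). \]
We have $L(t,0,0)=1$. Near $y=\theta=0$ each derivative of $L$ is bounded and $L_{\theta\theta}$ has a positive lower bound, uniformly in $t$ and $c$. For a function $f:SM\to\R$, the metric $(1+f)F$ has the Lagrangian $(1+f)L$. It is a Finsler metric if $\|f\|_{C^2}$ is small.

\begin{lemma}\label{gronwall}
For $T>0$ there is a constant $C_T$, depending only on $F$ and $T$, with the following property. Let $(1+f)F$ be a Finsler metric with $\|f\|_{C^1}$ sufficiently small. Then its geodesic with initial direction $\dot c(0)$ is a graph $u$ over $[-T,T]$, and $\|u\|_{C^1}\leq C_T\|f\|_{C^1}$.
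\end{lemma}

\begin{proof}
Let $p=((1+f)L)_\theta(t,u,u')$ be the momentum, and let $\Theta(t,y,.)$ be the inverse of $L_\theta(t,y,.)$. While $(u,u')$ remains small, the Euler--Lagrange equation gives
\[ u'=\Theta(t,u,p)+O(\|f\|_{C^1}),\qquad p'=L_y(t,u,u')+O(\|f\|_{C^1}). \]
So $(u,p)$ solves Hamilton's equations for $L$ up to an error $O(\|f\|_{C^1})$. It also starts $O(\|f\|_{C^1})$-close to the solution given by $c$. Now apply Gronwall's inequality.
\end{proof}

In particular, let $F_n=(1+f_n)F$ with $\|f_n\|_{C^1}\to0$, and let $v_n\to v$ in $SM$. Then the $F_n$-geodesics through $v_n$ converge to $c_v$ as graphs in $C^1_{loc}$. If $v_n\in\M(F_n)$, then $v\in\M(F)$, because the distance functions converge.

The \emph{index form} of $c$ is the quadratic form
\[ I(w)=\int\big(L_{\theta\theta}w'^2+2L_{\theta y}ww'+L_{yy}w^2\big)\,dt \]
on compactly supported $w\in H^1(\R)$, with coefficients evaluated at $(t,0,0)$. If $c$ is minimal, then $I\geq0$.

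A \emph{Jacobi field} is a function $J\in H^1_{loc}(\R)$ with $I(J,w)=0$ for all compactly supported $w$. The Jacobi fields are the normal components of the variations of $c$ through geodesics. They solve a linear system of first order for $(J,L_{\theta\theta}J'+L_{\theta y}J)$. Hence a bound for $J$ on an interval of unit length gives a bound for $J'$ there. This bound depends only on bounds for the second derivatives of $L$ and for $1/L_{\theta\theta}$.

For $T\geq1$ we fix smooth functions $\chi_T:\R\to[0,1]$ with support in $[-2T,2T]$, such that $\chi_T=1$ on $[-T,T]$ and $|\chi_T'|\leq2/T$. For a Jacobi field $J$ we have $I(J,\chi_T^2J)=0$, and so
\begin{equation}\label{cutoff}
I(\chi_TJ)=\int L_{\theta\theta}\,\chi_T'^2J^2\,dt\leq\frac CT\sup_{[-2T,2T]}J^2.
\end{equation}

\begin{lemma}\label{jacobi}
Let $c$ be minimal.
\begin{enumerate}
\item If $J\in H^1_{loc}(\R)$ and $I(\chi_TJ)\to0$ as $T\to\infty$, then $J$ is a Jacobi field.
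\item A bounded Jacobi field $J\not\equiv0$ has no zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $w$ have compact support. For large $T$, the Cauchy--Schwarz inequality for $I\geq0$ gives $I(J,w)^2=I(\chi_TJ,w)^2\leq I(\chi_TJ)I(w)\to0$.

(2) Suppose $J(t_0)=0$, and let $J^+:=1_{[t_0,\infty)}J\in H^1_{loc}$. Then $I(J^+,\chi_T^2J^+)=I(J,\chi_T^2J^+)=0$, so \eqref{cutoff} holds for $J^+$. By (1), $J^+$ is a Jacobi field. It vanishes on a half-line, so $J^+\equiv0$ and then $J\equiv0$.
\end{proof}

\subsection{Bounded Jacobi fields}

The obstruction to hyperbolicity is the set
\[ \B(F):=\{v\in\M(F): c_v\text{ has a Jacobi field with }J(0)=1,\ \sup|J|\leq2\}. \]
It is compact, by the bound for $J'$ mentioned above. The next lemma is a form of P. Eberlein's criterion \cite{eberlein}, cf.\ \cite{CI}.

\begin{lemma}\label{criterion}
If $\M(F)$ is not hyperbolic, then $\B(F)\neq\emptyset$. The set of metrics $F$ with $\M(F)$ hyperbolic is $C^2$-open.
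\end{lemma}

\begin{proof}
The Legendre transform conjugates $\phi_F^t$ to the Hamiltonian flow of the dual norm $F^*$ on the bundle of oriented codirections. This flow preserves the canonical contact planes, which are transverse to it, and an area form on them. A continuous $SL(2,\R)$ cocycle over a homeomorphism of a compact metric space is uniformly hyperbolic if and only if no non-zero vector has a bounded two-sided orbit \cite{DFLY}. So $\M(F)$ fails to be hyperbolic precisely if some non-zero contact vector over $\M(F)$ has a bounded orbit.

The normal component of such an orbit is a bounded Jacobi field $J\not\equiv0$. A time at which $|J|\geq\frac12\sup|J|$ gives a point of $\B(F)$.

Now let $F_n\to F$ in $C^2$, with $\M(F_n)$ not hyperbolic. Then $F_n^*\to F^*$ in $C^2$, so the Hamiltonian vector fields converge in $C^1$. Choose contact vectors of norm $1$ over $\M(F_n)$ whose orbits have norm at most $2$. A limit of these is a non-zero contact vector over $\M(F)$ with bounded orbit.
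\end{proof}

\section{The proof of the Main Theorem}\label{sec main}

\subsection{Sparse minimal directions}

A \emph{wedge at $x\in X$} is a non-degenerate closed arc $W\subset S_xX$ such that $c_v$ is minimal for all $v\in W$. Since $\M(F)$ is closed, $F$ has sparse minimal directions if and only if it has no wedges.

\begin{lemma}\label{cone}
Let $W$ be a wedge at $x$ on which $v\mapsto c_v(-\infty)$ is not constant. Then $\Omega:=\{c_v(t):v\in\operatorname{int}W,\ t<0\}$ contains the intersection of $X$ with a neighborhood of some point of $S^1$.
\end{lemma}

\begin{proof}
The map $(v,t)\mapsto c_v(t)$ is injective on $W\times(-\infty,0)$, so $\Omega$ is open by invariance of domain. The map is proper on $W\times(-\infty,0]$. Hence $\partial\Omega$ is contained in the two backward rays given by the endpoints of $W$.

By continuity, some $\eta=c_v(-\infty)$ with $v\in\operatorname{int}W$ differs from the endpoints of these two rays. A small neighborhood of $\eta$ intersects $X$ in a connected set which meets $\Omega$ and misses $\partial\Omega$.
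\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sparse} for genus $>1$]
Apply Theorem \ref{schroeder} to $F$ and to the reversed metric $v\mapsto F(-v)$. Take $\omega$ in both residual sets, and write $F$ for $\omega F$. Suppose that there is a wedge $W$ at $x$. We show that $\M(F)=SM$.

By Theorem \ref{schroeder} for the reversed metric, $v\mapsto c_v(-\infty)$ is injective on $W$. So Lemma \ref{cone} applies, and gives a point $\eta\in S^1$. Choose $\gamma_n\in\Gamma$ such that $\gamma_n^{-1}x\to\eta$ and $\gamma_nx$ converges to some $\xi\in S^1$. For any $o\in X$ we have $\gamma_n^{-1}o\to\eta$, so $\gamma_n^{-1}o\in\Omega$ for large $n$. Thus some minimal geodesic passes through $o$ and later through $\gamma_nx$. In the limit we find that $\xi$ belongs to
\[ \Xi:=\{\xi\in S^1:\text{every $o\in X$ lies on a minimal geodesic $c$ with }c(\infty)=\xi\}. \]
The set $\Xi$ is closed and $\Gamma$-invariant. As $\Gamma$ acts minimally on $S^1$, we get $\Xi=S^1$.

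Fix $o\in X$, and let $R\subset S_oX$ be the compact set of initial directions of rays. The endpoint map $R\to S^1$ is continuous and onto. It is also injective. Indeed, by Theorem \ref{schroeder} a ray from $o$ to $\xi$ must follow any minimal geodesic through $o$ with endpoint $\xi$, and such a geodesic exists. So $R$ is homeomorphic to a circle, which forces $R=S_oX$. Since $o$ is arbitrary, all geodesics are minimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sparse} for the torus]
For primitive $q\in\Z^2$, let $G_q$ be the set of all $\omega$ such that some point of $X$ lies on no $\omega F$-minimal geodesic of direction $q/|q|$.

\emph{The set $G_q$ is open.} By Theorem \ref{torus}, the minimal geodesics of direction $q/|q|$ are confined to strips parallel to $q$, of a width which is locally bounded in $\omega$. By minimality they advance in these strips at a uniform linear rate. Hence, as $\omega_n\to\omega$, a limit of such geodesics through a given point is again minimal, with the same direction.

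\emph{The set $G_q$ is dense.} Start with any $\omega F$ and a shortest closed curve $\sigma$ in the class $q$. Multiply the metric by $1+\alpha_1$, where $\alpha_1\geq0$ is $C^\infty$-small and vanishes exactly on $\sigma$. For the resulting metric $F_1$, the curve $\sigma$ is the only shortest closed curve in its class.

Choose $F_1$-minimal heteroclinics $h_+,h_-$, one in each sense, between two neighboring lifts of $\sigma$. Their projections to $M$ form, together with $\sigma$, a compact set of measure zero. Let $\alpha_2\geq0$ be a $C^\infty$-small function supported off this set, with $\alpha_2(x_0)>0$ at some point $x_0$. Put $F_2=(1+\alpha_2)F_1$. Again $\sigma$ is the only shortest closed curve in its class.

Suppose that an $F_2$-minimal geodesic $c$ of direction $q/|q|$ passes through a lift of $x_0$. Then $c$ is heteroclinic, and it has the same asymptotes, in the same order, as a translate $h$ of $h_+$ or $h_-$. Take longer and longer segments $c_n\subset c$ and $h_n\subset h$ whose corresponding endpoints approach each other. Writing $\ell_j$ for the $F_j$-length, we find a constant $d>0$ with
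\[ \ell_2(c_n)\geq\ell_1(c_n)+d\geq\ell_1(h_n)+d-o(1)=\ell_2(h_n)+d-o(1). \]
This contradicts the minimality of $c$, and density follows.

Finally, let $\omega\in\bigcap_qG_q$, and suppose that $\omega F$ has a wedge at $x$. By Theorem \ref{torus}, Lemma \ref{cone} applies. Since rational directions are dense, there is a primitive $q$ such that, for every $o\in X$, we have $o-nq\in\Omega$ for large $n$. Translating by $nq$, we find a minimal geodesic through $o$ and later through $x+nq$. A limit of these passes through $o$ and has direction $q/|q|$. This contradicts $\omega\in G_q$.
\end{proof}

\subsection{Flow boxes and soft geodesics}

Fix a Finsler metric $F$. Given $v\in SM$, choose a short arc in $M$ through the foot point of $v$ and transverse to $v$. The directions near $v$ which are based on this arc form a local section of the flow. On it we use coordinates $(Y,P)$, where $Y$ is a coordinate on the arc and $P$ is a coordinate in the fibers. The flow time $\tau$ is a third coordinate.

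By compactness and rescaling, we obtain finitely many embedded flow boxes
\[ U_i=\{(\tau_i,Y_i,P_i)\in[-a_i,a_i]\times[-3,3]^2\}\subset SM \]
whose \emph{cores} $[-a_i,a_i]\times[-1,1]^2$ cover $SM$. The functions $Y_i,P_i$ are constant along orbit segments in $U_i$. The lines $\{\tau_i=0,\ Y_i=\mathrm{const}\}$ are arcs in fibers of $SM\to M$. We extend $Y_i$ to a smooth function on $SM$, and we choose even, smooth functions $\beta_i\geq0$ with support in $(-a_i,a_i)$ and integral $1$.

For $z\in[-3,3]^2$, let $c_z$ be the geodesic which has the coordinates $(t,z)$ in $U_i$ at time $t\in[-a_i,a_i]$. Define compact sets $D_i\subset M_i\subset[-3,3]^2$ by
\begin{align*}
M_i&:=\{z\in[-3,3]^2: c_z\text{ is minimal}\},\\
D_i&:=\{z\in[-1,1]^2:\dot c_z(t)\in\B(F)\text{ for some }|t|\leq a_i\}.
\end{align*}
In graph coordinates along any geodesic, the first variation of $Y_i$ is
\[ \Lambda_iw(t):=\partial_yY_i(t,0,0)\,w(t)+\partial_\theta Y_i(t,0,0)\,w'(t). \]

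\begin{lemma}\label{Lambda}
Let $z\in M_i$, and let $J\not\equiv0$ be a bounded Jacobi field along $c_z$. Then $\Lambda_iJ$ is a non-zero constant on $[-a_i,a_i]$.
\end{lemma}

\begin{proof}
It is constant because $Y_i$ is a first integral in $U_i$. At the point $(t,y,\theta)=(0,0,0)$ the function $Y_i$ is constant along the flow and along the fiber, while $dY_i\neq0$. So $\Lambda_iJ(0)$ is a non-zero multiple of $J(0)$. By Lemma \ref{jacobi}, $J(0)\neq0$.
\end{proof}

Let $\kappa>0$ be small. It will be the size of our perturbation. Set $\delta:=\kappa/200$.

\begin{defn}
For $A\geq1$, a point $z\in M_i$ is \emph{$A$-soft} if there is $w\in C_c^\infty(-A,A)$ such that, along $c_z$,
\[ \|w\|_{C^1}\leq A,\qquad I(w)<\delta,\qquad \tfrac12<\Lambda_iw<2\ \text{ on }[-a_i,a_i]. \]
The point is \emph{soft} if it is $A$-soft for some $A$.
\end{defn}

The $A$-soft points form a relatively open subset of $M_i$, which increases with $A$. So a compact set of soft points consists of $A$-soft points for a single $A$.

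\emph{Every point of $D_i$ is soft.} To see this, normalize a bounded Jacobi field by $\Lambda_iJ=1$ on $[-a_i,a_i]$. By \eqref{cutoff} we can take $w=\chi_TJ$ with $T$ large.

\subsection{The perturbation}

A \emph{system of cutoffs} consists of the following data for each $i$: a subdivision of $[-2,2]$ into finitely many closed intervals, and for each of these intervals a smooth function $\zeta:\R\to[0,1]$ with support in $(-3,3)$.

\begin{lemma}\label{cutoffs}
If $F$ has sparse minimal directions, then there are a system of cutoffs and a number $A\geq 1$ with the following properties. Let $\zeta$ belong to an interval of the $i$-th subdivision, and let $Y$ lie in that interval.
\begin{enumerate}
\item If $(Y,P)\in M_i$, then $\zeta\equiv0$ near $P$ or $\zeta\equiv1$ near $P$.
\item If $(Y,P)\in D_i$, then $\zeta(P)=1$.
\item If $(Y,P)\in M_i$ and $\zeta(P)=1$, then $(Y,P)$ is $A$-soft.
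\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i$ and $Y_0\in[-2,2]$. The slice $S=\{P:(Y_0,P)\in M_i\}$ is compact and nowhere dense in $\R$, hence totally disconnected. The corresponding slice of $D_i$ is compact and consists of soft points. It therefore lies in a subset $S'\subset S\cap(-2,2)$ which is open and closed in $S$ and consists of soft points. These are all $A$-soft for some $A$.

Choose $\zeta$ equal to $1$ near $S'$ and equal to $0$ near $S-S'$. Then (1)--(3) hold for $Y=Y_0$. They also hold for all $Y$ near $Y_0$, since $M_i$ and $D_i$ are compact and $A$-softness is relatively open. The lemma now follows from the compactness of $[-2,2]$.
\end{proof}

We next define the profile. Let $\vartheta:\R\to[0,1]$ and $\rho:\R\to[0,\infty)$ be smooth, even functions with support in $(-1,1)$, such that $\vartheta=1$ on $[-\frac12,\frac12]$ and $\int\rho=1$. Put $\bar\vartheta:=\int\vartheta\in[1,2]$. Take numbers $0<\e<\kappa/4$ and $r>0$, and set $m:=\e/\kappa$. Let $\psi_r:\R\to\R$ be the function which vanishes near $-\infty$ and satisfies
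\begin{equation}\label{profile}
\psi_r''(y)=\e\,\vartheta\Big(\frac yr\Big)-\frac{\e\bar\vartheta}m\,\rho\Big(\frac y{mr}\Big).
\end{equation}
The right hand side is even and has integral zero. So $\psi_r$ is supported in $(-r,r)$, and
\begin{equation}\label{sizes}
|\psi_r|\leq4\e r^2,\qquad|\psi_r'|\leq2\e r,\qquad|\psi_r''|\leq C\kappa.
\end{equation}
We call the interval $|y|\leq mr$ the \emph{ridge}. Off the ridge we have $\psi_r''\geq0$, and $\psi_r''=\e$ for $mr<|y|\leq r/2$.

Let any system of cutoffs be given. For $k\in\Z$ with $|kr|\leq2$, let $\zeta_{i,k}$ be the cutoff of an interval of the $i$-th subdivision which contains $kr$. For $r<1$ we define
\begin{equation}\label{perturbation}
F_r:=(1+f_r)F,\qquad f_r:=\sum_i\sum_{|kr|\leq2}\beta_i(\tau_i)\,\zeta_{i,k}(P_i)\,\psi_r(Y_i-kr).
\end{equation}
Each summand is supported in the interior of $U_i$ and is extended by zero.

The parameters are chosen in the following order: first $\kappa$, then the cutoffs and $A$, then $\e$. Finally $r$ tends to $0$. The constants $C_0,C_1,C_2$ below depend only on $F$, the boxes and the functions $\beta_i,\vartheta,\rho$. The symbols $O(.)$ and $o(.)$ refer to $r\to0$, and may depend on all the earlier choices.

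For each $i$, at most two summands are non-zero at any point. Every term of a derivative of $f_r$ in which a cutoff is differentiated carries an additional factor $r$, by \eqref{sizes}. Hence, for small $r$,
\begin{equation}\label{norms}
\|f_r\|_{C^1}\leq C_0\,\e r,\qquad\|f_r\|_{C^2}\leq C_0\,\kappa.
\end{equation}
In particular, $F_r$ is a Finsler metric if $\kappa$ is small. In graph coordinates along an $F$-geodesic, its Lagrangian is
\begin{equation}\label{Lr}
L_r=L+\sum_{i,k}b_{i,k}\,\psi_r(Y_i-kr),\qquad b_{i,k}:=\beta_i(\tau_i)\,\zeta_{i,k}(P_i)\,L\geq0.
\end{equation}
The functions $b_{i,k}$ come from a finite list of smooth functions which does not depend on $r$.

If $F$ is reversible, we choose the boxes in pairs which are exchanged by $v\mapsto-v$, with coordinates $(\tau,Y,P)$ and $(-\tau,Y,P)$. Paired boxes have the same sets $M_i,D_i$ and the same $A$-soft points. We give them the same $\beta_i$ and the same cutoffs. Then $F_r$ is reversible.

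The next lemma says that, near soft points, minimal geodesics avoid the ridges.

\begin{lemma}\label{ridge}
Let $\kappa$ be sufficiently small, let $A\geq1$, and let $\e$ be sufficiently small in terms of $\kappa$ and $A$. Let $z=(Y,P)\in M_i$ be $A$-soft. Suppose that, along a sequence $r\to0$, we are given $v_r\in U_i$ and indices $k_r$ such that
\[ (Y_i,P_i)(v_r)\to z,\qquad|Y_i(v_r)-k_rr|\leq mr, \]
and such that $\zeta_{i,k_r}=1$ on a fixed neighborhood of $P$. Then $v_r\notin\M(F_r)$ for small $r$.
\end{lemma}

\begin{proof}
Let $w$ be as in the definition of softness. In graph coordinates along $c_z$, the $F_r$-geodesic through $v_r$ is a graph $u_r$ over $[-A,A]$, and $u_r\to0$ in $C^1$. Put
\[ y_{j}(t):=Y_j(t,u_r(t),u_r'(t)). \]
We compare this geodesic with the $F$-geodesic through $v_r$, along which $Y_i$ is constant in the box. By Lemma \ref{gronwall} and \eqref{norms},
\[ |y_i(t)-Y_i(v_r)|\leq C_1\e r=C_1\kappa\cdot mr \]
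for $t$ in a neighborhood of the support of $\beta_i$. We require $C_1\kappa\leq1$. Then, for these $t$,
\begin{equation}\label{inridge}
|y_i(t)-k_rr|\leq2mr.
\end{equation}

Set $\sigma:=8mr$. Writing $\ell_r$ for the $F_r$-length of a graph over $[-A,A]$, we consider
\[ \Delta:=\ell_r(u_r+\sigma w)+\ell_r(u_r-\sigma w)-2\ell_r(u_r). \]
The three graphs have the same endpoints, so it suffices to show that $\Delta<0$.

The term $L$ in \eqref{Lr} contributes $\sigma^2(I(w)+o(1))$ to $\Delta$. Consider now a summand with indices $(j,k)$, at a fixed time $t$. Passing from $u_r$ to $u_r\pm\sigma w$ changes $b_{j,k}$ by $O(r)$. It changes $Y_j$ by $\pm s_j+O(r^2)$, where
\[ s_j=\sigma\big(\Lambda_jw(t)+o(1)\big). \]
By \eqref{sizes}, this summand contributes to the integrand of $\Delta$ the amount
\begin{align*}
&b_{j,k}\big[\psi_r(y_j-kr+s_j)+\psi_r(y_j-kr-s_j)-2\psi_r(y_j-kr)\big]+O(r^3)\\
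&\qquad=b_{j,k}\int_\R(|s_j|-|x|)_+\,\psi_r''(y_j-kr+x)\,dx+O(r^3).
\end{align*}
Here $b_{j,k}$ is evaluated along $u_r$. The number of summands which contribute at time $t$ is bounded independently of $r$.

We split $\psi_r''$ into the two terms of \eqref{profile}. For the first term, we use $\sum_k\vartheta(y/r-k)\leq2$ and $\int(|s|-|x|)_+\,dx=s^2$. Moreover, $|\Lambda_jw|$ is bounded by a fixed multiple of $A$, and $t$ ranges over $[-A,A]$. So the first terms of all summands together contribute at most $C_2\e A^3\sigma^2$ to $\Delta$.

The contributions of the second term are all non-positive. We keep only the one with $(j,k)=(i,k_r)$, for times $t$ as in \eqref{inridge}. For small $r$ we have $s_i\geq\sigma/2=4mr$. The second term has integral $-\e\bar\vartheta r\leq-\e r$. By \eqref{inridge} it is supported where $|x|\leq3mr$, and there $s_i-|x|\geq mr$. Also $b_{i,k_r}\to\beta_i(t)$ uniformly on $[-a_i,a_i]$. So this term contributes at most
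\[ -\e mr^2(1+o(1))=-\kappa m^2r^2(1+o(1)). \]
Since $\sigma^2=64m^2r^2$, we arrive at
\[ \Delta\leq m^2r^2\big(64\delta+64\,C_2\e A^3-\kappa+o(1)\big). \]
We require $C_2\e A^3\leq\delta=\kappa/200$. Then $\Delta<0$ for small $r$.
\end{proof}

\subsection{Hyperbolicity}

\begin{proof}[Proof of Theorem \ref{thm perturb}]
Let $\kappa$ be small. Take the cutoffs and the number $A$ from Lemma \ref{cutoffs}, and take $\e$ as in Lemma \ref{ridge}. We show that $\M(F_r)$ is hyperbolic for all small $r$. In view of \eqref{norms}, this proves the theorem.

\emph{Step 1. For small $r$, all $v\in\M(F_r)\cap U_i$ and all $i,k$ we have}
\begin{equation}\label{avoid}
\zeta_{i,k}(P_i(v))>0\quad\Longrightarrow\quad|Y_i(v)-kr|>mr.
\end{equation}
Otherwise there are counterexamples $v_r,k_r$ along a sequence $r\to0$. We may assume that the index $i$ and the interval defining $\zeta=\zeta_{i,k_r}$ are fixed, and that $v_r$ converges. The limit lies in $\M(F)$, so $(Y_i,P_i)(v_r)\to z=(Y,P)\in M_i$. The number $Y=\lim k_rr$ lies in the closed interval belonging to $\zeta$.

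As $\zeta(P_i(v_r))>0$, the function $\zeta$ does not vanish identically near $P$. By Lemma \ref{cutoffs} (1) it equals $1$ near $P$, and by (3) the point $z$ is $A$-soft. Lemma \ref{ridge} now contradicts $v_r\in\M(F_r)$.

\emph{Step 2. Passing to a limit.} Suppose that $\M(F_r)$ is not hyperbolic along a sequence $r\to0$. By Lemma \ref{criterion} there are $v_r\in\B(F_r)$. We may assume that $v_r\to v\in\M(F)$.

In graph coordinates along $c_v$, the $F_r$-geodesics through $v_r$ are graphs $u_r$ with $u_r\to0$ in $C^1_{loc}$. The definition of $\B(F_r)$ gives Jacobi fields $J_r$ of $L_r$ along $u_r$. They satisfy $|J_r|\leq2+o(1)$ on each compact interval, and $J_r(t_r)\to1$ for some $t_r\to0$.

By \eqref{norms}, the second derivatives of $L_r$ and the function $1/(L_r)_{\theta\theta}$ are bounded independently of $r$. So the $J_r$ are bounded in $C^1$ on compact intervals. Along a subsequence,
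\[ J_r\to J\quad\text{locally uniformly and weakly in }H^1_{loc},\qquad J(0)=1,\quad|J|\leq2. \]

Let $I_r$ be the index form of $L_r$ along $u_r$, and let $I$ be the index form of $c_v$ for $F$. The estimate \eqref{cutoff}, applied to $L_r$, gives a constant $C$ such that for every $T\geq1$
\begin{equation}\label{small}
\limsup_{r\to0}I_r(\chi_TJ_r)\leq C/T.
\end{equation}
On the other hand, we differentiate \eqref{Lr} twice in $(y,\theta)$. By \eqref{sizes}, every term containing $\psi_r$ or $\psi_r'$ tends to zero uniformly. Hence, for $w$ supported in $[-2T,2T]$,
\begin{gather}
I_r(w)=I(w)+Q_r(w)+o(1)\|w\|_{H^1}^2,\label{split}\\
Q_r(w):=\sum_{i,k}\int b_{i,k}\,\psi_r''(Y_i-kr)\,(\Lambda_iw)^2\,dt.\notag
\end{gather}
Here $b_{i,k}$ and $Y_i$ are evaluated along $u_r$, while $\Lambda_i$ is taken along $c_v$.

The graph $u_r$ is $F_r$-minimal. So by \eqref{avoid}, \emph{every integrand in $Q_r$ is non-negative}. The form $I$ is non-negative as well, and therefore weakly lower semi-continuous. Now \eqref{small} and \eqref{split} give
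\begin{equation}\label{both}
I(\chi_TJ)\leq C/T,\qquad\limsup_{r\to0}Q_r(\chi_TJ_r)\leq C/T\qquad\forall T\geq1.
\end{equation}
By the first inequality and Lemma \ref{jacobi}, $J$ is a Jacobi field of $F$ along $c_v$. Thus $v\in\B(F)$.

\emph{Step 3. The contradiction.} The direction $v$ lies in the core of some box $U_i$, with coordinates $(\tau_0,z)$. By Step 2 we have $z=(Y,P)\in D_i$. Let $N$ be the support of the function $t\mapsto\beta_i(t+\tau_0)$. By Lemma \ref{Lambda}, $\Lambda_iJ$ is equal to a constant $d\neq0$ on $N$.

Let $r$ be small and $t\in N$. Choose $k$ such that $|Y_i-kr|\leq r/2$ at the point $(t,u_r(t),u_r'(t))$. As $r\to0$, the numbers $kr$ tend to $Y$, uniformly in $t\in N$. So any interval of the subdivision which contains $kr$ also contains $Y$. By Lemma \ref{cutoffs} (1) and (2), we get $\zeta_{i,k}(P_i)=1$ at this point. Then \eqref{avoid} shows that $|Y_i-kr|>mr$, so that $\psi_r''(Y_i-kr)=\e$.

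We drop all other terms of $Q_r$, which are non-negative. For $T$ with $N\subset[-T,T]$, weak lower semi-continuity yields
\[ \liminf_{r\to0}Q_r(\chi_TJ_r)\geq\e\,\liminf_{r\to0}\int_N\beta_i(t+\tau_0)\,(\Lambda_iJ_r)^2\,dt\geq\e d^2. \]
The right hand side is positive and independent of $T$. This contradicts \eqref{both}.
\end{proof}

It remains to deal with the second alternative in Theorem \ref{thm sparse}. The following lemma is a Finsler counterpart of R. Ruggiero's theorem on the creation of conjugate points \cite{ruggiero}.

\begin{lemma}\label{create}
If $\M(F)$ is not hyperbolic, then $F$ is a $C^2$ limit of metrics $\tilde F$ with $\M(\tilde F)\neq SM$. These can be chosen reversible if $F$ is reversible.
\end{lemma}

\begin{proof}
By Lemma \ref{criterion}, some $D_i$ contains a point $z=(Y,P)$. For any small $\kappa$, this point is $A$-soft for some $A$. In \eqref{perturbation} we take all cutoffs equal to one function $\zeta$ with $\zeta=1$ on $[-2,2]$, and we choose $\e$ as in Lemma \ref{ridge}. Let $k_rr\to Y$. By that lemma, the direction with coordinates $(0,k_rr,P)$ in $U_i$ is not in $\M(F_r)$ for small $r$. The claim follows from \eqref{norms}.
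\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main}]
Openness is part of Lemma \ref{criterion}. For density, let $\mathcal U$ be a $C^2$-open neighborhood of a metric $F$ with $\M(F)$ not hyperbolic. By Lemma \ref{create} there is $F_1\in\mathcal U$ with $\M(F_1)\neq SM$. This condition is open, since limits of minimal geodesics are minimal. By Theorem \ref{thm sparse}, there is then a conformal multiple $F_2\in\mathcal U$ of $F_1$ with sparse minimal directions. Theorem \ref{thm perturb} gives $F_3\in\mathcal U$ with $\M(F_3)$ hyperbolic. All three steps preserve reversibility.
\end{proof}

\subsection{The proofs of the corollaries}\label{sec cor}

We write $\M=\M(F)$ and $\phi^t=\phi^t_F$, and we assume that $\M$ is hyperbolic.

\begin{proof}[Proof of Corollary \ref{cor aubry}]
On an orientable surface, the shortest closed geodesics in non-trivial free homotopy classes are minimal \cite{morse,hedlund,zaustinsky}. The orbits in the Ma\~n\'e set of a non-zero cohomology class minimize the action of $\frac12F^2$ at a positive energy, among homologous curves with free time. Hence their lifts to $X$ minimize length. So all the sets in question are invariant subsets of $\M$.
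\end{proof}

\begin{proof}[Proof of Corollary \ref{cor gap}]
In a parallel normal frame, the linearized flow along $c$ is given by the equation $w''+K(\dot c)w=0$. By hyperbolicity, this equation has an exponential dichotomy with constants independent of $c$. Hence the self-adjoint operator $H=-\frac{d^2}{dt^2}-K(\dot c)$ on $L^2(\R)$ has a Green's function which is bounded by $C'e^{-\lambda|t-s|}$, with $C'$ independent of $c$. Thus $\|H^{-1}\|\leq2C'/\lambda$. Since $c$ is minimal, we have $H\geq0$. Therefore $H\geq\lambda/(2C')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor dimension}]
This is the usual argument for hyperbolic sets of volume preserving flows. Let $Z$ be the set of all $v\in\M$ whose strong unstable manifold $W^{uu}(v)$ lies in $\M$. It is compact and invariant, and it contains the weak unstable manifolds of its points.

Suppose that $v\in Z$. The local strong stable manifolds through the points of a weak unstable disc around $v$ fill a neighborhood of $v$. Every orbit starting in this neighborhood converges to $Z$. Recurrent points are dense, so the neighborhood lies in $Z$. Thus $Z$ is open and closed. Hence $\M=SM$, and the flow is Anosov.

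Now suppose that $Z=\emptyset$. By compactness, every $W^{uu}(v)$ with $v\in\M$ contains a point at a bounded leaf distance from $v$ and at a definite distance from $\M$. We flow backwards for a fixed time. Then for every small $\ell>0$ we obtain $\ell'>0$ such that each local manifold $W^{uu}_\ell(v)$, $v\in\M$, contains a point at distance $\geq\ell'$ from $\M$.

Given $v\in\M$ and a small $s>0$, choose $T>0$ with $s\,\|d\phi^T|_{E^u_v}\|=\ell$. The quantities $s\,\|d\phi^t|_{E^u_v}\|$, $0\leq t\leq T$, decay exponentially in $T-t$. So, for $\ell$ fixed and small enough, bounded distortion gives a constant $C$, independent of $v$ and $s$, with two properties:
\begin{itemize}
\item the ball $B(v,Cs)$ contains $\phi^{-T}W^{uu}_\ell(\phi^Tv)$;
\item the map $\phi^T$ is $(C\ell/s)$-Lipschitz on $B(v,2Cs)$.
\end{itemize}
Hence $B(v,2Cs)$ contains a ball of radius $s\min\{C,\ell'/(C\ell)\}$ which is disjoint from $\M$. So $\M$ is porous, and a porous subset of a $3$-manifold has Hausdorff dimension less than $3$.
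\end{proof}

\end{document}
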